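\documentclass{amsart}
\usepackage{amssymb,amsmath,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\GF}{\mathrm{GF}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Aff}{\mathrm{Aff}}

\title[Transversal matroids and field size]{Lattice path matroids and
transversal matroids: exponential lower bounds on field size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every transversal matroid on $n$ elements is representable over every
field with at least $2^n$ elements. We show that exponential size is
necessary: there are transversal matroids on $n$ elements that are
representable over no field with fewer than $2^{cn}$ elements, where
$c$ is a positive constant. These matroids have presentations by sets
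of bounded size. We also show that certain lattice path matroids are
not representable over almost all prime fields of order below $2^{cn}$.
Thus, the bound in the theorem of Piff and Welsh is optimal up to the
constant in the exponent, even for lattice path matroids. The proofs
turn a representation into a random walk on a linear group and use
expansion in such groups. As an application, we obtain sparse patterns
of parity checks for which maximally recoverable codes need
exponentially large fields.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper determines, up to the constant in the exponent, how large a
field is needed to represent transversal matroids. Piff and
Welsh~\cite{pw} proved in 1970 that a transversal matroid is
representable over all sufficiently large fields, and Atkin~\cite{atkin}
gave an explicit bound, which is exponential in the number $n$ of
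elements. Such a bound can be very far from the truth: uniform matroids
can have exponentially many bases, yet fields with about $n$ elements
suffice for them. We show that for suitable transversal matroids every
field of representation has $2^{\Omega(n)}$ elements.

The question is already of interest for the lattice path matroids of
Bonin, de Mier, and Noy~\cite{bmn}. These transversal matroids include
the uniform matroids and share much of their good behavior; for
instance, their Tutte polynomials can be computed in polynomial time.
Ardila~\cite{ardila} gave a linear lower bound on the field size for
the Catalan matroids. Motivated by secret sharing, Ball, Padr\'o,
Weiner, and Xing~\cite{bpwx} studied the problem for bi-uniform
matroids, and Padr\'o~\cite{padro} studied efficient constructions of
representations of lattice path matroids. For transversal matroids in
general, the best earlier lower bounds that we know of come from coding
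theory~\cite{ggy,klr} and have the form $2^{\Omega(\sqrt n)}$; they are
discussed in Section~\ref{sec:codes}.

The facts that we need about matroids are reviewed in the first part of
Section~\ref{sec:back}. The second part states the two deep results on
which we rely: a theorem of Breuillard and Gamburd on the Cayley graphs
of $\SL_2(p)$, and Kazhdan's property~(T) for groups of elementary
matrices.

Section~\ref{sec:lpm} treats lattice path matroids. In a representation
of the matroid of a long narrow region, lattice paths give
projectivities of a line, and no such projectivity may take a certain
point to a certain other point. Expansion shows that this is impossible
when the region is long compared with the logarithm of the order of the
field. We get an exponential lower bound for all prime fields outside a
sparse set of exceptions (Theorem~\ref{thm:lpm}), which is enough to
show that the Piff--Welsh theorem requires exponentially large fields
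within this class.

The next four sections prove the main result
(Theorem~\ref{thm:main}), which excludes \emph{all} small fields but
uses transversal matroids of a more general kind. Two obstacles must be
overcome. The first is that expansion is not known for arbitrary
generators of a linear group. In Section~\ref{sec:networks} we construct
matroids in whose representations the elementary integer matrices are
forced to appear. The second is that different parts of a
representation can be defined over different subfields, in which case
the random walk can stall. Section~\ref{sec:average} gives estimates
for walks that pass through many subfields, and
Section~\ref{sec:routes} shows how to visit the parts of the matroid in
an order to which these estimates apply. The proof is completed in
Section~\ref{sec:proof}.

The last section translates the main theorem into the language of
erasure codes.

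We write $[n]$ for $\{1,2,\dots,n\}$. The \emph{degree} of a finite
field is its degree over its prime field, and $JJ'$ is the compositum
of the subfields $J$ and $J'$.

\section{Background}\label{sec:back}

In this section we fix our terminology for transversal matroids and
state the results on expansion that are used later. Undefined terms
from matroid theory can be found in Oxley~\cite{ox}.

The \emph{transversal matroid} with \emph{presentation}
$(A_1,\dots,A_r)$ has as its independent sets the partial transversals
of this set system. Form the matrix whose entry in row $i$ and column
$e$ is an indeterminate $x_{ie}$ if $e\in A_i$ and is zero otherwise.
Edmonds~\cite{edmonds} observed that this matrix represents the matroid.

\begin{dfn}
For a transversal matroid $M$, let $q_-(M)$ be the least order of a
field over which $M$ is representable. Let $q_+(M)$ be the least prime
power $q$ such that $M$ is representable over every field with at least
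$q$ elements.
\end{dfn}

The following form of the Piff--Welsh theorem is well known.

\begin{lemma}\label{lem:upper}
A transversal matroid $M$ with $b$ bases is representable over every
field with more than $b$ elements. In particular, if $M$ has $n\geq 1$
elements, then $q_-(M)\leq q_+(M)\leq 2^n$.
\end{lemma}

\begin{proof}
Take a presentation by $r(M)$ sets. The product of the $b$ nonzero
maximal minors of the matrix above has degree at most $b$ in each
indeterminate, so it has a nonzero value over any such field.
\end{proof}

Let $P$ and $Q$ be lattice paths from $(0,0)$ to $(m,r)$, written as
words in the steps $E=(1,0)$ and $N=(0,1)$, with $P$ weakly below $Q$.
Let $l_i$ and $u_i$ be the positions of the $i$-th letter $N$ in $Q$
and in $P$, respectively. The \emph{lattice path matroid} $M[P,Q]$
of~\cite{bmn} is the transversal matroid on $[m+r]$ presented by the
intervals $N_i=\{l_i,\dots,u_i\}$. Its bases correspond to the paths
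between $P$ and $Q$. Appending an East step to both paths adds a loop.

We turn to expansion. For disjoint sets $X$ and $Y$ of vertices of a
graph, let $e(X,Y)$ be the number of edges between them. There is a
constant $h$, with $0<h\leq 1$, such that for every large even $n$ some
simple cubic graph $G_n$ on a set $V$ of $n$ vertices satisfies
\begin{equation}\label{eq:expander}
e(X,V-X)\geq h|X| \quad\text{whenever } |X|\leq n/2
\end{equation}
(see~\cite{boll}). We fix $h$ and the graphs $G_n$ once and for all.

The next theorem is Corollary~1.1 of Breuillard and Gamburd~\cite{bg}.

\begin{thm}\label{thm:bg}
For each $\delta>0$ there are $\varepsilon>0$ and a set
$\mathcal{P}_\delta$ of primes, with at most $x^\delta$ members below
$x$ for every $x>1$, such that the following holds for each prime
$p\notin\mathcal{P}_\delta$. If $\Sigma$ is a symmetric generating set
of $\SL_2(p)$ and $X$ contains fewer than half of the elements of
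$\SL_2(p)$, then $|\Sigma X-X|\geq\varepsilon|X|$.
\end{thm}

For $i\ne j$, let $u_{ij}(a)$ be the elementary matrix that adds $a$
times coordinate $j$ to coordinate $i$. In a unitary representation of
a group, we say that $g$ \emph{moves} the vector $f$ by $\|gf-f\|$.
This quantity is the same for $g$ and $g^{-1}$, and it is subadditive
on products.

\begin{thm}\label{thm:T}
There is a constant $\kappa\geq 1$ with the following property. Let $J$
be a finite field that is generated by two elements $a$ and $b$, and
let $f$ be a vector in a unitary representation of $\SL_3(J)$. If all
the matrices $u_{ij}(1)$, $u_{ij}(a)$, and $u_{ij}(b)$ move $f$ by at
most $\varepsilon$, then every element of $\SL_3(J)$ moves $f$ by at
most $\kappa\varepsilon$.
\end{thm}

Indeed, $\SL_3(J)$ is a quotient of the group generated by the
$3\times3$ elementary matrices over $\mathbb{Z}[x,y]$, and that group
has property~(T) by work of Shalom and Vaserstein; see~\cite{shalom}
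and~\cite[Theorem 1.1]{ej}. The case of finite quotients, which is all
that we need, is due to Kassabov and Nikolov~\cite{kn}.

\section{Representations of lattice path matroids}\label{sec:lpm}

In this section we prove an exponential lower bound for the matroids of
certain regions of bounded width. Let $R_t$ be the lattice path matroid
$M[P,Q]$ on $6t+12$ elements, where
$$P=(E^5N)^{t+1}E^3N^3 \quad\text{and}\quad Q=N^3E^3(NE^5)^{t+1}.$$

\begin{thm}\label{thm:lpm}
For each $\delta>0$ there is a constant $c>0$ such that if $R_t$ is
representable over $\GF(p)$, where $p$ is a prime not in
$\mathcal{P}_\delta$, then $p>e^{ct}$.
\end{thm}

Take $\delta=1/2$. For large $t$, the prime number theorem gives a
prime outside $\mathcal{P}_\delta$ between $e^{ct}/2$ and $e^{ct}$. By
adding loops and using Lemma~\ref{lem:upper}, we get the following
corollary.

\begin{cor}\label{cor:lpm}
The maximum of $q_+(M)$ over the lattice path matroids $M$ on $n$
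elements is $2^{\Theta(n)}$.
\end{cor}

The next lemma extracts from a representation of $R_t$ the information
that we need.

\begin{lemma}\label{lem:proj}
If $R_t$ is representable over $\GF(p)$, then there are subsets
$\Gamma_2,\dots,\Gamma_{t-1}$ of $\PGL_2(p)$ and points
$z_2,\dots,z_{t-1}$ of the projective line such that
\begin{itemize}
\item[(i)] $\Gamma_i$ has six elements, including the identity, and
they all fix $z_i$, and
\item[(ii)] if $a<b$, the point $y$ is fixed by a nonidentity element
of $\Gamma_a$, and the point $x$ is fixed by a nonidentity element of
$\Gamma_b$, then $x\notin\Gamma_{b-1}\cdots\Gamma_{a+1}\,y$; in
particular, $x\ne y$.
\end{itemize}
\end{lemma}

\begin{proof}
For $i\in[t]$, let $B_i$ be $\{6i+1,\dots,6i+6\}$. The sets of the
presentation that contain an element of $B_i$ are $N_{i+1}$, $N_{i+2}$,
and $N_{i+3}$. By Hall's theorem, a subset $I$ of
$B_1\cup\dots\cup B_t$ is independent if and only if
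\begin{equation}\label{eq:hall}
|I\cap(B_i\cup\dots\cup B_j)|\leq j-i+3 \quad\text{for all } i\leq j.
\end{equation}
View the elements as points of a projective space. Each $B_i$ spans a
plane $V_i$. Since $B_i\cup B_{i+1}$ has rank four,
$\ell_i=V_i\cap V_{i+1}$ is a line. Let $2\leq i\leq t-1$. Since
$B_{i-1}\cup B_{i+1}$ has rank five, the lines $\ell_{i-1}$ and
$\ell_i$ of $V_i$ are distinct; let $z_i$ be their common point.
By~(\ref{eq:hall}), no $e\in B_i$ is in $V_{i-1}$ or $V_{i+1}$, so
projection from $e$ is a projectivity $\pi_e:\ell_{i-1}\to\ell_i$. It
fixes $z_i$.

Suppose that $\pi_e(x)=\pi_f(x)=y$ for distinct $e,f\in B_i$. Then
either $x=y=z_i$, and this point is in both $V_{i-1}$ and $V_{i+1}$, or
both $x$ and $y$ are on the line through $e$ and $f$. In particular,
$\pi_e$ and $\pi_f$ agree in at most two points, so they are distinct.
Identify all of the lines $\ell_i$ by using one fixed projection from
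each $B_i$, and let $\Gamma_i$ be $\{\pi_e:e\in B_i\}$. Then (i) holds.

Let $x$ and $y$ be as in (ii). By the last paragraph, $y$, as a point
of $\ell_a$, is in the span of a set $Y$ that consists either of two
elements of $B_a$ or of three elements of $B_{a-1}$. Likewise $x$, as a
point of $\ell_{b-1}$, is in the span of a set $X$ that consists either
of two elements of $B_b$ or of three elements of $B_{b+1}$. If
$x=\pi_{e_{b-1}}\cdots\pi_{e_{a+1}}(y)$ with $e_i\in B_i$, then $x$ is
also in the span of $Y\cup\{e_{a+1},\dots,e_{b-1}\}$. This is
impossible, since this set is disjoint from $X$ and its union with $X$
satisfies~(\ref{eq:hall}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lpm}]
The points $z_i$ are distinct, so $t\leq p+3$. By decreasing $c$, we
may therefore assume that $p\geq7$.

Let $\Gamma$ be the union of three consecutive sets $\Gamma_i$, and let
$H$ be the group that it generates. We claim that $H$ contains
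$\PSL_2(p)$. By Lemma~\ref{lem:proj}, $H$ fixes no point, and three
points have stabilizers in $H$ of order at least six. If the claim
fails, then by Dickson's classification~\cite{dickson}, $H$ has order
prime to $p$ and is cyclic, dihedral, $A_4$, $S_4$, or $A_5$. The
stabilizers are then cyclic. Hence $H$ is cyclic or dihedral, and the
three stabilizers lie in one cyclic subgroup. However, the nonidentity
elements of a cyclic group of order prime to $p$ all have the same
fixed points, and there are at most two of these. This proves the
claim.

Since $\PSL_2(p)$ has index at most two in $H$, Schreier's lemma shows
that it is generated by those of its elements that are products of at
most three members of $\Gamma\cup\Gamma^{-1}$. Their preimages form a
symmetric generating set $\Sigma$ of $\SL_2(p)$ of bounded size. Let
$X$ be a set of fewer than $(p+1)/2$ points of the line. By applying
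Theorem~\ref{thm:bg} to $\{g:gz_2\in X\}$, we get
$|\Sigma X-X|\geq\varepsilon|X|$. The quantity $|gX-X|$ is subadditive
in $g$ and is unchanged by inverting $g$, so some $g\in\Gamma$
satisfies
\begin{equation}\label{eq:grow}
|gX-X|=|g^{-1}X-X|\geq\varepsilon'|X|,
\end{equation}
where $\varepsilon'>0$ depends only on $\delta$. Also, since $H$ is
transitive, $\Gamma$ preserves no set of exactly $(p+1)/2$ points.

For $2\leq i\leq t-2$, consider the sets
$$X_i=\Gamma_i\cdots\Gamma_3\,z_2 \quad\text{and}\quad
Y_i=\Gamma_{i+1}^{-1}\cdots\Gamma_{t-2}^{-1}\,z_{t-1}.$$
They are disjoint by Lemma~\ref{lem:proj}. Each $\Gamma_i$ contains the
identity, so~(\ref{eq:grow}) gives
$|X_{i+3}|\geq(1+\varepsilon')|X_i|$ as long as $|X_i|<(p+1)/2$. Thus,
for a constant $C$ that depends only on $\delta$, the set $X_i$
contains more than half of the line if $i\geq C\ln p$. The same is true
of $Y_i$ if $t-i\geq C\ln p$. It follows that $t=O(\ln p)$.
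\end{proof}

It is conjectured that no exceptional primes are needed in
Theorem~\ref{thm:bg}; see~\cite{bb}. This would remove the exceptions
from Theorem~\ref{thm:lpm}, but it would say nothing about fields that
are not prime. We do not know whether Corollary~\ref{cor:lpm} holds
with $q_-$ in place of $q_+$.

\section{Transversal matroids from networks}\label{sec:networks}

In this section we define the matroids that appear in the main theorem,
and we show how their representations give rise to walks in an affine
space. We speak of the nodes and arcs of a directed graph, reserving
the words vertex and edge for $G_n$.

Let $D$ be a directed graph without loops, and let $Z$ be the set of
all of its nodes and arcs. For $y,z\in Z$, write $y\to z$ if $y$ is the
tail of the arc $z$ or $z$ is the head of the arc $y$. Let
$Z'=\{z':z\in Z\}$ be a disjoint copy of $Z$. We define $T(D)$ to be
the transversal matroid on $Z'\cup Z$ presented by the sets
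$$A_y=\{y',y\}\cup\{z:y\to z\}, \qquad y\in Z.$$

\begin{dfn}
The directed graph $D_n$ has node set $V\times[80]$, where $V$ is the
vertex set of $G_n$. It has an arc from $(u,i)$ to $(v,j)$ whenever $u$
and $v$ are adjacent. The set $\{v\}\times[80]$ is the \emph{fiber}
over $v$.
\end{dfn}

The matroid $T(D_n)$ has $38560\,n$ elements, and each set in its
presentation has at most $242$ elements. The following theorem is the
main result of this paper.

\begin{thm}\label{thm:main}
There is a constant $c>0$ such that, for all large even $n$, the
matroid $T(D_n)$ is not representable over any field with at most
$e^{cn}$ elements.
\end{thm}

\begin{cor}\label{cor:main}
The maximum of $q_-(M)$ over the transversal matroids $M$ on $n$
elements is $2^{\Theta(n)}$.
\end{cor}

We start by restating the problem in terms of paths. A \emph{weighting}
of $D$ over a field $F$ assigns a nonzero element $w(a)$ of $F$ to each
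arc $a$, and the weight of a directed path is the product of the
weights of its arcs. We say that $w$ is \emph{cancellation-free} if,
whenever a set $S$ of arcs contains no directed cycle and contains a
path from a node $x$ to another node $y$, the weights of the paths in
$S$ from $x$ to $y$ have a nonzero sum. The next lemma is an instance
of the classical connection between paths and
transversals~\cite{ip,lind}.

\begin{lemma}\label{lem:weights}
If $T(D)$ is representable over $F$, then $D$ has a cancellation-free
weighting over $F$.
\end{lemma}

\begin{proof}
Take a representation $[\,I\mid X\,]$ in which the identity matrix
corresponds to the basis $Z'$. A square submatrix of $X$ is nonsingular
if and only if its columns form a transversal of the sets $A_y$ that
are indexed by its rows. In particular, after scaling columns we have
$X=I-Y$, where $Y_{yz}\ne0$ if and only if $y\to z$. Give an arc $a$
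from $x$ to $y$ the weight $Y_{xa}Y_{ay}$.

Let $S$, $x$, and $y$ be as in the definition, and restrict $X$ and $Y$
to the rows and columns that are indexed by the nodes and by $S$. Then
$Y$ is nilpotent, $\det X=1$, and the $(x,y)$ entry of
$X^{-1}=\sum_jY^j$ is the sum in question. Up to sign, this entry is
the minor of $X$ that omits row $y$ and column $x$. Choose a path in
$S$ from $x$ to $y$. Match each row on the path to its successor, and
match every other row to itself. This shows that the minor is nonzero.
\end{proof}

For a fixed characteristic $p$, this lemma easily gives exponential
bounds. If $D$ consists of $t$ parallel paths, then no nonempty set of
their weights sums to zero, so a theorem of Olson~\cite{olson} gives
$|F|\geq p^{t/(p-1)}$. This bound deteriorates as $p$ grows, and for
$p>t$ the weights can all be $1$.

From here on, $w$ is a weighting of $D_n$ over a finite field $F$ of
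characteristic $p$. A \emph{diamond} is a quadruple $(x,y,y',z)$ of
distinct nodes such that $y$ and $y'$ lie over one vertex $v$, and $x$
and $z$ lie over neighbors $u$ and $u'$ of $v$; we allow $u=u'$. Its
\emph{center} is $v$, its \emph{support} is $\{u,v,u'\}$, and its
\emph{ratio} is
$$\frac{w(xy')\,w(y'z)}{w(xy)\,w(yz)}.$$
The \emph{field} of a set of diamonds is the subfield of $F$ that their
ratios generate. For $U\subseteq V$, let $K(U)$ be the field of the set
of diamonds with support in $U$.

\begin{dfn}\label{dfn:strip}
A \emph{strip over $U$} is a sequence $L_0,L_1,L_2,\dots$ of finitely
many disjoint sets of nodes, called \emph{layers}, such that $L_0$ has
one node, every other layer has five nodes, each layer lies over a
single vertex of $U$, and consecutive layers lie over adjacent
vertices. The strip \emph{carries} the sequence of diamonds
$(x_j,y_j,y_j',z_j)$ if there are indices $t_j$, with $t_1\geq3$ and
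$t_{j+1}\geq t_j+3$, for which
$$x_j\in L_{t_j-1},\qquad y_j,y_j'\in L_{t_j},\qquad z_j\in L_{t_j+1}.$$
\end{dfn}

For a finite field $K$, let $\Aff(K)$ be the group of invertible affine
maps of $K^3$. Let $\tau$ be the translation by $(1,0,0)$, and let
$d(\rho)$ be the diagonal matrix with entries $\rho,1,1$.

\begin{dfn}
A \emph{switch} for nonzero elements $\rho_1,\dots,\rho_s$ of $K$ is a
list $\Gamma$ of $s+12$ elements of $\Aff(K)$ such that, for some fixed
$g\in\Aff(K)$, each of the maps $u_{ij}(1)$, $\tau$,
$d(\rho_1),\dots,d(\rho_s)$ has the form
$g\gamma^{-1}\gamma'g^{-1}$ with $\gamma,\gamma'\in\Gamma$.
\end{dfn}

The following lemma plays the role that Lemma~\ref{lem:proj} played in
the last section. The gain is that the matrices $u_{ij}(1)$ occur no
matter what the weights are.

\begin{lemma}\label{lem:switch}
Assume that $w$ is cancellation-free, and let $K$ be $K(U)$. Assume
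that a sequence of diamonds is carried by a strip over $U$ and is cut
into consecutive nonempty blocks $C_1,\dots,C_t$. Then there are a
point $\xi\in K^3$ and switches $\Gamma_1,\dots,\Gamma_t$ in $\Aff(K)$,
with $\Gamma_l$ a switch for the ratios in $C_l$, such that
$0\notin\Gamma_t\cdots\Gamma_1\,\xi$.
\end{lemma}

\begin{proof}
We use only the arcs that go from a layer to the next one; these form
no directed cycle. For each node $y$ of the strip, let $c(y)$ be the
weight of some path from $L_0$ to $y$. Any such path can be turned into
any other by changing one inner node at a time, and each change
multiplies the weight by the ratio of a diamond. Hence
$c(x)w(xy)/c(y)$ is in $K$ for each arc $xy$. Replacing $w(xy)$ by this
value affects neither the ratios of diamonds nor the vanishing of sums
over paths with given ends. Thus we may assume that all weights are in
$K$.

In each layer other than $L_0$, give four nodes the labels $0,1,2,3$.
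Do this so that $x_j$, $y_j$, and $z_j$ have label $1$ and $y_j'$ has
no label. Call an arc \emph{straight} if its ends have the same label.
If $C_l$ starts with the $j$-th diamond, let the $l$-th \emph{section}
of the strip start at the layer $L_{t_j-2}$; it ends where the next
section starts, or at the last layer. Consider the following sets of
arcs in the $l$-th section.
\begin{itemize}
\item[(a)] $S_1$ is the set of all straight arcs. For $i=2,3$, the set
$S_i$ is obtained from $S_1$ by using, in the first step of the
section, the arcs from $i$ to $1$ and from $1$ to $i$ in place of the
straight arcs at $1$ and $i$.
\item[(b)] For $i\in[3]$ and $j\in\{0,1,2,3\}$ with $j\ne i$, the set
$S_{ij}$ is $S_i$ together with the arc from $j$ to $1$ in the first
step.
\item[(c)] For each diamond $(x,y,y',z)$ in $C_l$, take $S_1$ with the
path $xyz$ replaced by $xy'z$.
\end{itemize}
There are $|C_l|+12$ such sets $S$. For each, let $M(S)$ be the
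$4\times4$ matrix whose $(i,j)$ entry is the sum of the weights of the
paths in $S$ from node $j$ of the first layer of the section to node
$i$ of its last layer. If $a_j$ is the weight of the arc from $j$ to
$1$ in the first step, then $M(S_i)$ is a monomial matrix and
$$M(S_{ij})=M(S_i)\,u_{ij}(a_j/a_i).$$
For a diamond with ratio $\rho$, the matrix of the set in (c) is
$M(S_1)$ with column $1$ multiplied by $\rho$.

These matrices are invertible, and in row $0$ only the diagonal entry
is nonzero. Thus they induce affine maps in the coordinates
$(X_1/X_0,X_2/X_0,X_3/X_0)$; let $\Gamma_l$ be the list of these maps.
In the coordinates $a_iX_i/(a_0X_0)$, the matrix $u_{ij}(a_j/a_i)$
becomes $u_{ij}(1)$ for $i,j\in[3]$, the matrix $u_{10}(a_0/a_1)$
becomes $\tau$, and diagonal maps are unchanged. Hence $\Gamma_l$ is a
switch.

Before the first section, use the four arcs from $L_0$ to the labeled
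nodes of $L_1$, followed by straight arcs. The weights of the four
resulting paths are homogeneous coordinates of a point $\xi$. Now
choose one of the sets (a)--(c) in each section. Every labeled node of
the last layer can be reached from $L_0$ by the chosen arcs. Since $w$
is cancellation-free, no coordinate of the corresponding image of $\xi$
is zero.
\end{proof}

\section{Averaging over switches}\label{sec:average}

In this section we estimate the rate at which random choices from a
sequence of switches spread a point over $K^3$. Let $K$ be a field of
order $p^k$. Let $\mathcal{M}(K)$ be the set of maximal proper
subfields of $K$ if $k>1$; if $k=1$, let its only member be $\{0\}$.
In both cases, a set that is contained in no member of $\mathcal{M}(K)$
is nonempty and generates $K$.

The group $\Aff(K)$ acts unitarily on the space $\mathcal{H}$ of
complex functions on $K^3$ whose values sum to zero. All operators
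below act on $\mathcal{H}$. For a subfield $J$, let $H(J)$ be the group
of maps $x\mapsto gx+v$ with $g\in\SL_3(J)$ and $v\in J^3$. A
\emph{projection of type $J$} is the average of the elements of a
conjugate of $H(J)$ in $\Aff(K)$; it is the orthogonal projection onto
the vectors fixed by that conjugate. Note that a projection of type $K$
is zero.

\begin{lemma}\label{lem:gap}
There is a constant $C_1\geq1$ with the following property. Let $A$ be
the average of the elements of a switch for $\rho_1,\dots,\rho_s$,
where $s\geq1$, and let $J$ be the field that $\rho_1,\dots,\rho_s$
generate. Then there is a projection $\Pi$ of type $J$ such that
\begin{equation}\label{eq:gap}
\|Af\|\leq\|(1-\alpha)f+\alpha\Pi f\|
\end{equation}
for all $f\in\mathcal{H}$ and all $\alpha$ with
$0<\alpha\leq(2s)^{-C_1}$.
\end{lemma}

\begin{proof}
By conjugating, we may assume that $g$ is the identity in the
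definition of a switch. Let $\varepsilon$ be the maximum of
$\|\gamma f-\gamma'f\|$ over the switch. Then
$$\|f\|^2-\|Af\|^2
=\frac{1}{2(s+12)^2}\sum_{\gamma,\gamma'}\|\gamma f-\gamma'f\|^2
\geq\frac{\varepsilon^2}{(s+12)^2}.$$
Each of $u_{ij}(1)$, $\tau$, and $d(\rho_l)$ moves $f$ by at most
$\varepsilon$. The matrices $u_{1j}(\rho_l)$ and $u_{j1}(\rho_l)$ are
conjugates of $u_{1j}(1)$ and $u_{j1}(1)$ by $d(\rho_l)^{\pm1}$, and
for $\{i,j\}=\{2,3\}$ the matrix $u_{ij}(\rho_l)$ is the commutator of
$u_{i1}(1)$ and $u_{1j}(\rho_l)$. Hence every $u_{ij}(\rho_l)$ moves
$f$ by at most $8\varepsilon$.

For a subfield $J'$, let $\mu(J')$ be the greatest amount by which an
element of $\SL_3(J')$ moves $f$. By Theorem~\ref{thm:T}, we have
$\mu(J')\leq8\kappa\varepsilon$ if $J'$ is generated by one $\rho_l$.
Since every finite field has a single generator, the same theorem gives
$\mu(J'J'')\leq\kappa\max\{\mu(J'),\mu(J'')\}$. Merging fields in pairs
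yields $\mu(J)\leq8\kappa^{2+\log_2s}\varepsilon$. Every nontrivial
translation in $H(J)$ is conjugate to $\tau$ under $\SL_3(J)$, so each
element of $H(J)$ moves $f$ by at most $3\mu(J)+\varepsilon$. Let $\Pi$
be the average over $H(J)$. Then
$\|f-\Pi f\|\leq25\kappa^{2+\log_2s}\varepsilon$, so for a suitable
$C_1$,
$$\|Af\|^2\leq\|f\|^2-2(2s)^{-C_1}\|f-\Pi f\|^2.$$
The square of the right side of~(\ref{eq:gap}) is
$\|f\|^2-(2\alpha-\alpha^2)\|f-\Pi f\|^2$, so the result follows.
\end{proof}

When $J$ is a proper subfield, the lemma says nothing about the vectors
that $\Pi$ fixes. The next lemma shows that no vector survives a
sequence of projections whose types have large intersections and
together generate $K$.

\begin{lemma}\label{lem:product}
Let $\Pi_1,\dots,\Pi_t$ be projections of types $J_1,\dots,J_t$, where
$t\geq1$. If $J_1\cdots J_t=K$ and $|J_{i-1}\cap J_i|\geq q_0$ for
$2\leq i\leq t$, then $\|\Pi_t\cdots\Pi_1\|\leq t\,q_0^{-1/4}$.
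\end{lemma}

\begin{proof}
Let $\Pi_i$ be the average over the group $H_i$, and let
$\overline H_i$ be the group of linear parts of $H_i$; this is a
conjugate of $\SL_3(J_i)$. Let $W_1\subseteq K^3$ be the group of
translations in $H_1$. For $i>1$, let $W_i$ be the additive group
generated by the images of $W_{i-1}$ under $\overline H_i$.

The additive span of $\SL_3(J_i)$ is a ring that contains all the
matrices $u_{jl}(a)-I$, so it is the ring of all $3\times3$ matrices
over $J_i$. In particular, it contains the scalars in $J_i$. By
induction, $W_i$ is a vector space over $J_1\cdots J_i$. Since $W_1$
contains a basis of $K^3$, we get $W_t=K^3$.

Let $\Theta_i$ be the average of the translations in $W_i$. Then
$\Theta_1\Pi_1=\Pi_1$ and $\Theta_t=0$. Insert
$\Theta_i+(I-\Theta_i)$ after each $\Pi_i$ in turn. We see that it
suffices to prove, for $i>1$, that
$$\|(I-\Theta_i)\Pi_i\Theta_{i-1}\|\leq q_0^{-1/4}.$$
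Since $H_i$ normalizes $W_i$ and $W_{i-1}\subseteq W_i$, this operator
is $\Pi_i(\Theta_{i-1}-\Theta_i)$. By taking adjoints, we are reduced
to showing that
\begin{equation}\label{eq:leak}
\|(\Theta_{i-1}-\Theta_i)f\|^2\leq q_0^{-1/2}\|f\|^2
\end{equation}
for every $f$ that is fixed by $H_i$.

Expand $f$ in the additive characters of $K^3$. The absolute values of
the coefficients are constant on the orbits of $\overline H_i$, and
$\Theta_{i-1}-\Theta_i$ retains exactly the characters that are trivial
on $W_{i-1}$ but not on $W_i$. Thus~(\ref{eq:leak}) follows from this
claim: if $\chi$ is nontrivial on $W_i$, then for a uniformly random
$\bar g\in\overline H_i$, the character $\chi\circ\bar g$ is trivial on
$W_{i-1}$ with probability at most $q_0^{-1/2}$.

Let $J$ be $J_{i-1}\cap J_i$. Write $\chi=\psi\circ\phi$, where $\psi$
is a nontrivial character of $J$ and $\phi:K^3\to J$ is $J$-linear.
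Write $\bar g=g_0gg_0^{-1}$ with $g_0$ fixed and $g\in\SL_3(J_i)$.
Since $\chi$ is nontrivial on $W_i$, there is an $x\in W_{i-1}$ for
which
$$\varphi(g)=\phi(g_0gg_0^{-1}x)$$
is a nonzero $J$-linear function on the $3\times3$ matrices over $J_i$.
Since $Jx\subseteq W_{i-1}$, the event in the claim implies that
$\varphi(g)=0$. Now $\varphi$ is a sum of $J$-linear functions of the
three columns, and one of these, say $\varphi_1$, is nonzero. The last
two columns of $g$ span a uniformly random two-dimensional subspace $Y$
of $J_i^3$. Given those columns, the first column is uniform on a coset
of $Y$, so $\varphi(g)$ is uniform on $J$ unless $\varphi_1$ vanishes
on $Y$. That happens for at most one $Y$. Hence the probability is at
most
$$\frac1{|J|}+\frac1{|J|^2+|J|+1}\leq|J|^{-1/2}\leq q_0^{-1/2}.$$
This proves the claim.
\end{proof}

We now combine the two lemmas. The device of writing an expanding
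operator as a mixture of complete averaging and a contraction is
familiar from the theory of expander graphs; see~\cite{rv}.

\begin{thm}\label{thm:batch}
Let $0<\alpha\leq1/2$. For $i\in[t]$, let $A_i$ be an average of
elements of $\Aff(K)$ that satisfies~(\ref{eq:gap}) for all $f$, with a
projection $\Pi_i$ of type $J_i$. Assume that $|J_i\cap J_j|\geq q_0$
for all $i$ and $j$, and that each member of $\mathcal{M}(K)$ fails to
contain $J_i$ for at least $b$ indices $i$. Then
$$\|A_t\cdots A_1\|\leq k\,e^{-\alpha b}+t\,e^{3\alpha t}q_0^{-1/4}.$$
\end{thm}

\begin{proof}
The inverse of $(1-\alpha)I+\alpha\Pi_i$ is
$(I-\alpha\Pi_i)/(1-\alpha)$. Thus
$$A_i=A_i'\bigl((1-\alpha)I+\alpha\Pi_i\bigr),\quad\text{where}\quad
A_i'=\frac{A_i(I-\alpha\Pi_i)}{1-\alpha}.$$
By~(\ref{eq:gap}) we have $\|A_i'\|\leq1$. Also, $A_i'$ is a linear
combination of elements of $\Aff(K)$ in which the absolute values of
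the coefficients sum to at most $(1+\alpha)/(1-\alpha)\leq e^{3\alpha}$.

Let $S$ be a random subset of $[t]$ that contains each index
independently with probability $\alpha$. Then $A_t\cdots A_1$ is the
expected value of the product $A_S$ whose $i$-th factor is $A_i'\Pi_i$
if $i\in S$ and is $A_i'$ otherwise. With probability at most
$k\,e^{-\alpha b}$, some member of $\mathcal{M}(K)$ contains $J_i$ for
all $i\in S$; in this case we use the bound $\|A_S\|\leq1$. For any
other $S$, expand each $A_i'$ in group elements and move these elements
to the left. This conjugates the projections but preserves their types.
Lemma~\ref{lem:product} applies to each term, so
$\|A_S\|\leq t\,e^{3\alpha t}q_0^{-1/4}$.
\end{proof}

\section{Strips in an expander}\label{sec:routes}

In this section we find a strip to which Theorem~\ref{thm:batch}
applies. The weighting may be defined over a proper subfield of $F$
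apart from a few places, so we first discard such places. We then
gather nearby diamonds into blocks with large fields, and finally we
put the blocks in an order that mixes their fields well.

\begin{thm}\label{thm:routes}
For each $\epsilon$ with $0<\epsilon\leq0.01$, there is a constant
$a\geq1$ such that the following holds for all large even $n$ and every
weighting of $D_n$ over a field $F$ with $|F|\leq2^n$. There is a set
$U\subseteq V$ such that, with
$$K=K(U),\quad |K|=p^k,\quad m=[F:K],\quad s=a\,m^{\epsilon},\quad
r=\lceil n^{0.2}\rceil,$$
some strip over $U$ carries a sequence of diamonds that can be cut into
consecutive blocks, and the blocks into $r$ consecutive batches, so
that
\begin{itemize}
\item[(i)] each block has at least one and at most $s$ diamonds, and
its field has degree at least $k^{0.95}$,
\item[(ii)] each batch has at most $2n/r$ blocks, and
\item[(iii)] for each $J\in\mathcal{M}(K)$, each batch has at least
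$n/(rs)$ blocks whose fields are not contained in $J$.
\end{itemize}
\end{thm}

Note that $km\leq n$. We prepare for the proof with two lemmas, in
which $F$ is as in the theorem.

\begin{lemma}\label{lem:core}
For each $\theta$ with $0<\theta\leq1/2$, there is a constant
$c_\theta$, with $0<c_\theta\leq1/2$, such that for large $n$ there are
a set $U$ of at least $3n/4$ vertices and a set $\mathcal{D}$ of
diamonds with the following properties, where $K=K(U)$, $m=[F:K]$, and
$\eta=c_\theta m^{-\theta}$.
\begin{itemize}
\item[(a)] Each $X\subseteq U$ with $|X|\leq|U|/2$ has at least
$h|X|/6$ neighbors in $U-X$.
\item[(b)] The diamonds in $\mathcal{D}$ have disjoint supports, all
contained in $U$.
\item[(c)] For each $J\in\mathcal{M}(K)$, at least $\eta n$ diamonds in
$\mathcal{D}$ have ratios outside $J$.
\end{itemize}
\end{lemma}

\begin{proof}
Among the sets of at least $n/3$ vertices, choose $U$ to minimize
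$$\Psi(U)=e(U,V-U)+\frac{hn}4\,[F:K(U)]^{-\theta}.$$
Since $\Psi(V)\leq hn/4$, inequality~(\ref{eq:expander}) gives
$|U|\geq3n/4$. Removing vertices from $U$ does not increase the second
term of $\Psi$.

For $X$ as in (a), the set $U-X$ has at least $n/3$ vertices, so the
choice of $U$ gives $e(X,U-X)\geq e(X,V-U)$. The sum of these two
numbers is at least $h|X|$, and the graph is cubic, so (a) follows. In
particular, $U$ induces a connected subgraph.

Fix $J\in\mathcal{M}(K)$. Among the diamonds with support in $U$ and
ratio outside $J$, take a maximal family $\mathcal{D}_J$ with disjoint
supports, and let $Z$ be the union of these supports. We claim that
\begin{equation}\label{eq:Z}
|Z|\geq\frac{h}{12}(1-2^{-\theta})\,m^{-\theta}n.
\end{equation}
If $K$ is a prime field, then $Z$ meets every edge within $U$, so
$|Z|\geq(|U|-1)/3$, which suffices. Otherwise $K(U-Z)\subseteq J$. We
may assume that $|Z|\leq n/4$, and then
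$$0\leq\Psi(U-Z)-\Psi(U)\leq3|Z|
-\frac{hn}4(1-2^{-\theta})\,m^{-\theta}.$$
This proves~(\ref{eq:Z}). Note that $|\mathcal{D}_J|\geq|Z|/3$.

The number of diamonds whose support contains a given vertex is at most
an absolute constant $B$. Let each vertex of $U$ pick, independently
and uniformly, a diamond whose support contains that vertex and lies in
$U$. Let $\mathcal{D}$ consist of the diamonds that are picked by all
vertices of their supports. Then (b) holds. The members of
$\mathcal{D}_J$ belong to $\mathcal{D}$ independently, each with
probability at least $B^{-3}$. Put
$c_\theta=h(1-2^{-\theta})/(72B^3)$. The expected size of
$\mathcal{D}\cap\mathcal{D}_J$ is at least $2\eta n$, so by Chernoff's
inequality (c) fails for $J$ with probability at most $e^{-\eta n/4}$.
Since $\eta n\geq c_\theta\sqrt n$ and $|\mathcal{M}(K)|\leq n$, some
choice satisfies (c).
\end{proof}

For the rest of this section, paths and distances refer to the subgraph
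induced by $U$. The \emph{block} of a subset of $U$ is the set of
diamonds in $\mathcal{D}$ whose centers are in that subset.

\begin{lemma}\label{lem:cells}
There is a constant $C_2\geq1$, depending only on $h$, such that in the
situation of Lemma~\ref{lem:core} there are disjoint connected subsets
of $U$, called \emph{cells}, with the following properties, where $k$
is the degree of $K$. Each cell has at most $\eta^{-C_2}$ vertices, its
block is nonempty, and the field of its block has degree at least
$k^{0.95}$. For each $J\in\mathcal{M}(K)$, at least $2\eta^{C_2}n$ of
these blocks have fields not contained in $J$.
\end{lemma}

\begin{proof}
Put $R=2\lceil\ln(40/\eta)/\ln(1+h/6)\rceil$. By (a), if a subset of
$U$ has at least $\eta n/40$ vertices, then more than half of $U$ is
within distance $R/2$ of it. Thus any two such subsets are within
distance $R$ of each other. For $J\in\mathcal{M}(K)$, let $X_J$ be the
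set of centers of the diamonds in $\mathcal{D}$ with ratios outside
$J$. Then $|X_J|\geq\eta n$, so fewer than $\eta n/40$ vertices of $U$
are at distance greater than $R$ from $X_J$.

If $k>1$, then $[K:J]$ is a prime; let $k_J$ be the largest power of it
that divides $k$. If $k=1$, let $k_J$ be $1$. The product of the
numbers $k_J$ is $k$, and $k_J$ divides the degree of each subfield of
$K$ that is not contained in $J$. Call a vertex $v$ \emph{poor} if
$$\sum_{J\,:\,\mathrm{dist}(v,X_J)>R}\ln k_J>\frac{\ln k}{20}.$$
By summing the left side over $v$, we see that at most $\eta n/2$
vertices are poor. If $v$ is not poor, then the block of the ball of
radius $R$ about $v$ has a field of degree at least $k^{0.95}$.

Take a maximal set $Y$ of vertices that are not poor and whose pairwise
distances exceed $2R$. Assign each vertex within distance $2R$ of $Y$
to a nearest member of $Y$, breaking ties by a fixed order on $Y$. The
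class of $y\in Y$ is connected, contains the ball of radius $R$ about
$y$, and has at most $3^{2R+1}$ vertices. The cells are the classes
with nonempty blocks. Every vertex that is not poor is in some class,
so at least $\eta n/(2\cdot3^{2R+1})$ cells meet $X_J$. Since
$\eta\leq1/2$, we have $4\cdot3^{2R+1}/\eta\leq\eta^{-C_2}$ for a
constant $C_2$ that depends only on $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:routes}]
Apply the two lemmas with $\theta=\epsilon/C_2$, and put
$a=c_\theta^{-C_2}$, so that $s=\eta^{-C_2}$. The blocks of the cells
satisfy (i), and for each $J\in\mathcal{M}(K)$ at least $2n/s$ of them
have fields not contained in $J$. It remains to order them and to
construct the strip.

Walk around a spanning tree of $U$, omitting the final return to the
start. This walk has $2|U|-2$ terms, and each vertex of $U$ occurs in
it at least once and at most three times. Cut it into
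$\lceil n^{0.4}\rceil$ \emph{pieces} of nearly equal length. Each piece
has between $n^{0.6}/6$ and $3n^{0.6}$ distinct vertices. Attach each
cell to one piece that meets it.

Assign the pieces, with their cells, independently and uniformly to $r$
batches. Each number in (ii) and (iii) is a sum of independent terms
between $0$ and $3n^{0.6}$. Its mean is at most $n/r$ in the case of
(ii), and at least $2n/(rs)\geq n^{0.78}$ in the case of (iii). By
Chernoff's inequality, each of these at most $r(n+1)$ requirements
fails with probability at most $\exp(-n^{0.18}/24)$. Fix an assignment
that meets them all, and list the pieces batch by batch.

We next join each piece to the following one by a path with $O(\ln n)$
vertices, in such a way that the joining paths are disjoint. The set
$Z$ of vertices on the paths already chosen has size
$O(n^{0.4}\ln n)$. By (a), a set $X\subseteq U-Z$ with
$n^{0.6}/7\leq|X|\leq|U|/2$ has at least $h|X|/7$ neighbors in
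$U-(X\cup Z)$. Thus, from each of the two pieces, more than half of $U$
can be reached by paths of length $O(\ln n)$ that avoid $Z$. This gives
the next joining path.

Now form a single walk. On arriving at a piece, go back along it to its
beginning, run through it, and go back to the start of the next joining
path. This visits each vertex at most $9+1$ times. During the forward
run, on first meeting a cell that is attached to the piece, insert a
closed walk around a spanning tree of the cell. This adds at most three
visits to each vertex. During that closed walk, on first meeting the
center $v$ of a diamond $(x,y,y',z)$ in the block, insert the closed
walk $v,u,v,u',v$, where $x$ and $z$ lie over $u$ and $u'$. By (b),
this adds at most two visits to each vertex. Finally, put one more step
at the start of the walk.

The walk visits each vertex at most $16$ times, and each fiber has $80$
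nodes, so we can lift the visits to disjoint layers. By (b), each fiber
meets at most one diamond in $\mathcal{D}$, so we can do this with $x$,
$\{y,y'\}$, and $z$ in the layers of the three middle terms of the
inserted walk $v,u,v,u',v$. The resulting strip carries the diamonds
block by block and batch by batch.
\end{proof}

\section{The lower bound for all fields}\label{sec:proof}

We now put the results of the last three sections together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C_1$ be as in Lemma~\ref{lem:gap}, put $\epsilon=0.01/(C_1+1)$,
let $a$ be as in Theorem~\ref{thm:routes}, and put
$c=(2a)^{-C_1-1}/8$. Assume that $n$ is large and that $T(D_n)$ is
representable over a field $F$ with $|F|\leq e^{cn}$. By
Lemma~\ref{lem:weights}, there is a cancellation-free weighting of
$D_n$ over $F$. Apply Theorem~\ref{thm:routes}, keep its notation, and
put
$$\lambda=\ln|K|\leq cn/m.$$

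Suppose that any subsequence of the diamonds is cut into consecutive
nonempty blocks. Lemma~\ref{lem:switch} gives a point $\xi$ and a
switch for each block. Let $A$ be the product of the averages of these
switches, the first acting first. For $x\in K^3$, let $f_x\in\mathcal H$
be the indicator function of $x$ minus the constant $|K|^{-3}$. The
probability that independent random choices from the switches take
$\xi$ to $0$ is $|K|^{-3}+\langle Af_\xi,f_0\rangle$. This probability
is zero and $\|f_x\|\leq1$, so
\begin{equation}\label{eq:lower}
\|A\|\geq e^{-3\lambda}.
\end{equation}
We obtain a contradiction to~(\ref{eq:lower}) in each of two cases.

Assume first that $\lambda<n^{0.1}$. From each batch keep, for each
$J\in\mathcal{M}(K)$, one diamond with ratio outside $J$, and regard
the diamonds kept from a batch as a single block. Each of these $r$
blocks has at most $\log_2n$ diamonds, and its field is $K$. A
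projection of type $K$ is zero, so Lemma~\ref{lem:gap} gives
$$\|A\|\leq\exp\bigl(-n^{0.2}(2\log_2n)^{-C_1}\bigr)<e^{-3\lambda}.$$

Now assume that $\lambda\geq n^{0.1}$. We use the blocks of
Theorem~\ref{thm:routes}. Put
$$b=\frac n{rs},\qquad \Lambda=\frac{4\lambda}r+\ln(2n),\qquad
\alpha=\frac\Lambda b.$$
Since $1\leq m\leq n$, for large $n$ we have
$$(2s)^{C_1}\alpha\leq(2a)^{C_1+1}m^{0.01}
\left(\frac{4c}m+\frac{r\ln(2n)}n\right)\leq1.$$
Thus $\alpha\leq1/2$, and inequality~(\ref{eq:gap}) holds with this
$\alpha$ for every block. If the fields of two blocks have degrees $j$
and $j'$, then their intersection has degree
$\gcd(j,j')\geq jj'/k\geq k^{0.9}$. Hence Theorem~\ref{thm:batch}
applies to each batch with $q_0=p^{k^{0.9}}$. Since $k\leq2\lambda$, we
have $\ln q_0\geq\lambda^{0.9}/2$. The number $t$ of blocks in a batch
satisfies $t\leq n$ and $\alpha t\leq2s\Lambda$. Therefore the product
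of the averages in one batch has norm at most
$$k\,e^{-\Lambda}+n\exp\bigl(6s\Lambda-\lambda^{0.9}/8\bigr).$$
From $n^{0.1}\leq\lambda\leq n$ and $s\leq a\,n^{0.01}$ we get
$$\frac{s\Lambda}{\lambda^{0.9}}\leq4a\,n^{-0.09}+a\,n^{-0.08}\ln(2n),$$
and the right side tends to zero. Since $\ln n\leq\Lambda\leq s\Lambda$,
the second term in the bound on the norm is at most $e^{-\Lambda}$ for
large $n$. Thus each batch contributes a factor of at most
$(k+1)e^{-\Lambda}\leq e^{-4\lambda/r}$. There are $r$ batches, so
$\|A\|\leq e^{-4\lambda}$. This again contradicts~(\ref{eq:lower}).
\end{proof}

Corollary~\ref{cor:main} follows by adding loops to $T(D_n)$ and using
Lemma~\ref{lem:upper}. The constant $c$ that the proof gives is very
small, and we have made no attempt to improve it.

\section{Connections with maximally recoverable codes}\label{sec:codes}

The following problem arises in the design of codes for distributed
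storage; see~\cite{ghjy}.

\medskip

\noindent{\sc The maximal recoverability problem.} A \emph{topology} of
length $n$ is a list $(A_1,\dots,A_r)$ of subsets of $[n]$. A code with
this topology is the kernel of an $r\times n$ matrix whose $i$-th row
vanishes outside $A_i$. Such a code is \emph{maximally recoverable} if
it corrects every set of erasures that is corrected by some code with
the same topology over some field. How large a field does such a code
require?

\medskip

A set of erasures can be corrected if and only if the corresponding
columns are independent. Thus the code is maximally recoverable if and
only if the matrix represents the transversal matroid presented by
$(A_1,\dots,A_r)$.

Gopalan, Hu, Kopparty, Saraf, Wang, and Yekhanin~\cite{ghkswy} proved a
superpolynomial lower bound for a topology on a square grid. Kane,
Lovett, and Rao~\cite{klr} improved it to $2^{\Omega(\sqrt n)}$, and a
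bound of the same form follows, for a suitable choice of parameters,
from the work of Gopi, Guruswami, and Yekhanin~\cite{ggy} on local
reconstruction codes. Brakensiek, Dhar, and Gopi~\cite{bdg} obtained
exponential lower bounds for tensor codes, but in that setting
different checks are required to have the same coefficients.
Theorem~\ref{thm:main} shows that the supports of the checks alone can
force exponential size, even when they are all small.

\begin{cor}
There is a constant $c>0$ such that, for infinitely many $n$, some
topology of length $n$ that consists of $n/2$ sets, each with at most
$242$ elements, has no maximally recoverable code over any field with
at most $2^{cn}$ elements.
\end{cor}

\end{document}
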